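\documentclass[11pt,a4paper,reqno]{article}
\usepackage{amsmath,amssymb}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{assumption}{Assumption}
\numberwithin{equation}{section}
\newenvironment{Proof}{\noindent{\bfseries Proof. }}{\hfill\rule{5pt}{6pt}\medskip\par}
\newcommand{\step}[1]{\par\medskip\noindent{\bfseries #1}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\W}{\mathbb{W}}
\newcommand{\cP}{\mathcal{P}_\varepsilon}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\eps}{\varepsilon}
\newcommand{\teps}{\tilde\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\re}{\operatorname{Re}}
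\newcommand{\im}{\operatorname{Im}}

\title{Two-scale expansions and nonexistence of small breathers for nonlinear Klein-Gordon equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the nonrelativistic regime, the fast and slow scales of the nonlinear Klein-Gordon equation can be separated to every order by a Chapman-Enskog expansion. Uniformly accurate schemes are built on this fact. We ask whether the scales separate {\em exactly} for the soliton of the limit Schr\"odinger equation, that is, whether small breathers exist. We prove that they do not, for every focusing nonlinearity of degree at most three. This includes the cubic equation and the $\phi^4$ model, for which nonexistence was predicted by Segur and Kruskal in 1987. No Stokes constant is evaluated. For a general analytic nonlinearity, we show that a sequence of small breathers forces a continuous family of them, and that such a family forces the vanishing of explicit polynomials in the Taylor coefficients of the nonlinearity. For the equations above, these polynomials are shown to be nonzero by reduction modulo large primes.
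\end{abstract}

\tableofcontents

\section{Introduction}

We study real solutions of the nonlinear Klein-Gordon equation
\begin{equation}\label{kg}
\pa_t^2u-\pa_x^2u+u+f(u)=0,\qquad x\in\R,\qquad f(u)=a_2u^2+a_3u^3+\cdots,
\end{equation}
which have size $\eps$, vary over lengths $1/\eps$ and are observed over times $1/\eps^2$. When $f$ is cubic, a rescaling turns this regime into the nonrelativistic limit, with small parameter $\eps^2$. The solution oscillates rapidly under an envelope governed by a cubic Schr\"odinger equation.

Chartier, Crouseilles, Lemou and M\'ehats \cite{cclm} showed how to compute such solutions with an accuracy independent of $\eps$. They treat the fast phase $\tau$ as an independent variable and prepare the initial profile by a Chapman-Enskog expansion. Each new term of the expansion removes one more order of residual oscillation; see \cite{clmv,wz} for later developments. This raises the question whether the process can be completed, so that no oscillation is left. The simplest test is the soliton of the limit equation. An exact steady profile for it is a solution of \eqref{kg} which is periodic in time and localized in space, in other words a {\em breather}. For the sine-Gordon equation, such profiles exist:
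\begin{equation}\label{sg}
u=4\arctan\frac{\eps\cos\tau}{\cosh\eps z},\qquad (\tau,z)=\frac{(t,x)}{\sqrt{1+\eps^2}}.
\end{equation}

For other nonlinearities, the formal expansion exists to all orders \cite{dhn,ki}, and there are periodic solutions with very small tails which do not decay \cite{gs,lu}. Segur and Kruskal \cite{sk} argued, by matched asymptotics and the numerical evaluation of a Stokes constant, that the tails cannot be removed for the $\phi^4$ model. Rigorous nonexistence results concern perturbations of the sine-Gordon family \cite{bmw,de} and breathers which are odd in $x$ \cite{kmm}. The closest work is that of Gomide, Guardia, Seara and Zeng \cite{ggsz}. For odd analytic $f$, they exclude small single-bump breathers when a certain Stokes constant is nonzero, and they show that it is generically nonzero. This does not decide the question for a prescribed nonlinearity, nor when the constant vanishes, and the $\phi^4$ nonlinearity is not odd. To our knowledge, the problem was open for both the $\phi^4$ and the cubic equation.

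Our main result settles it for every $f=a_2u^2+a_3u^3$ whose limit equation is focusing. {\em Given $M\geq1$, if $\eps$ is small enough, then the only real solution of \eqref{kg} with period $2\pi\sqrt{1+\eps^2}$ such that
\begin{equation}\label{loc}
|u(t,x)|\leq M\eps\, e^{-\eps|x|/M}
\end{equation}
is $u=0$} (Theorem \ref{main}). Condition \eqref{loc} says that the rescaled solution stays bounded and localized in the limit. Two intermediate results hold for every focusing analytic $f$, odd or not. Small breathers exist either for all small $\eps$ or for none (Theorem \ref{dich}). In the first case, all but finitely many terms of an explicit sequence $\cR_k$ of polynomials in $a_2,a_3,\ldots$ vanish (Theorem \ref{alg}).

The main idea is to replace the transcendental Stokes constant by algebraic quantities, by letting $\eps$ become complex. A sequence of breathers forces two Borel sums of the Chapman-Enskog coefficients to coincide. The obstruction to existence is then $O(e^{-c/|\eps|})$ in a domain so wide that it must vanish identically; such domains were used by Ilyashenko \cite{il} for Dulac's problem. We next continue in $\eps$ up to the imaginary axis. There, radiation resonates with the expansion of the breather at spatial infinity, and $\cR_k$ is the coefficient of the resonant term. Quantities of this kind are known in physics as tree amplitudes of particle production, whose vanishing is the signature of integrability \cite{ak,do}. They are sums of very many terms of both signs, but they simplify modulo a prime of the size of $k$.

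The results concern the class \eqref{loc} only. They say nothing about large breathers, or about several bumps at distances much larger than $1/\eps$, and they give no lower bound on the radiation.

\bigskip

The plan is the following. Section \ref{s2} introduces the stationary two-scale equation, its two expansions, and a tool to pass from approximate to exact solutions. In Section \ref{s3}, we go from a sequence of breathers to a continuum. The algebraic obstruction is derived in Section \ref{s4}. It is applied to nonlinearities of degree at most three in Section \ref{s5}.

\section{Two-scale formulation of the breather problem}\label{s2}

In this section, we write the equation for steady profiles and build accurate approximate solutions, for complex values of the parameter and of the space variable.

\subsection{Setting of the problem}

The following assumption is in force throughout. It says that the limit equation has a soliton.

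\begin{assumption}\label{ass}
The function $f(u)=\sum_{n\geq2}a_nu^n$ is real analytic near $0$, and $\Lambda:=\frac{10}{3}a_2^2-3a_3>0$.
\end{assumption}

We set $b_*=\sqrt{2/\Lambda}$. We also set $m=3$ if $f$ is odd and $m=2$ otherwise; this is the lowest harmonic which can radiate.

\begin{definition}
An $(\eps,M)$-breather is a real continuous solution $u\not\equiv0$ of \eqref{kg}, in the sense of distributions, which has period $2\pi\sqrt{1+\eps^2}$ in $t$ and satisfies \eqref{loc}. Equation \eqref{kg} {\em has small breathers} if, for some $M\geq 1$, there are $(\eps,M)$-breathers with arbitrarily small $\eps>0$.
\end{definition}

In the variables $(\tau,z)$ of \eqref{sg}, a breather is $2\pi$-periodic in $\tau$ and solves
\begin{equation}\label{P}
\cP(u):=\pa_\tau^2u-\pa_z^2u+(1+\eps^2)(u+f(u))=0.
\end{equation}
We shall allow $\eps$, $z$ and $u$ to be complex, $\eps$ being always small. We write $u=\sum_lu_l(z)e^{il\tau}$ and use the Wiener algebra $\W$, with norm $\|u\|=\sum|u_l|$. We also need the algebra norm $\|u\|_2=\sum(1+|l|)^2|u_l|$. Equation \eqref{P} is understood harmonic by harmonic:
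\begin{equation}\label{modes}
u_l''-\nu_l^2u_l=(1+\eps^2)f(u)_l,
\end{equation}
where $\nu_0=\sqrt{1+\eps^2}$, $\nu_{\pm1}=\eps$, and $\nu_l=i\sqrt{l^2-1-\eps^2}$ for $|l|\geq2$. When $G_l$ decays fast enough, a solution of $v_l''-\nu_l^2v_l=G_l$ is
\begin{equation}\label{ivp}
v_l(z)=\int_z^\infty\frac{\sinh\nu_l(z'-z)}{\nu_l}\,G_l(z')\,dz'.
\end{equation}

\begin{lemma}\label{apriori}
Fix $M$. For small $\eps$, every $(\eps,M)$-breather satisfies
$$\|u(z)\|+|u_0'(z)|\leq C\eps e^{-\eps|z|/M},\qquad \sup|u|\geq c\,\eps,$$
with $C,c>0$ independent of $\eps$. Moreover, there is $\alpha\in\mathbb C$ such that
$$u=e^{-\eps z}(\alpha e^{i\tau}+\bar\alpha e^{-i\tau})+O(e^{-3\eps z/2})\quad\mbox{in $\W$, as }z\to+\infty.$$
\end{lemma}
\begin{Proof}
Let $G=(1+\eps^2)f(u)$. For $|l|\geq2$, no nonzero solution of the homogeneous equation tends to $0$ at infinity. Hence $u_l$ is given by \eqref{ivp}, and also by its mirror image. For $|l|\leq1$, $u_l$ is the convolution of $G_l$ with $-e^{-\nu_l|z|}/(2\nu_l)$. By Minkowski's inequality, $(u,\pa_zu)$ is continuous in $H^1_\tau\times L^2_\tau$ and tends to $0$ at infinity. The harmonics $|l|\geq2$ have $H^1_\tau$ norm at most $C\eps e^{-\eps|z|/M}$, and the first bound follows.

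The same formulas improve a decay $O(e^{-\gamma z})$ to $O(e^{-2\gamma z})$, apart from a term $\alpha e^{-\eps z}$ in $u_1$ when $2\gamma>\eps$. Finitely many iterations give the asymptotic formula.

Finally, let $S=\sup|u|$, and let $w$ be $u$ without its harmonics $\pm1$. With brackets denoting the mean in $\tau$, conservation of energy in $z$ gives
$$\big\langle(\pa_zu)^2+(\pa_\tau u)^2\big\rangle=(1+\eps^2)\Big\langle u^2+2\int_0^uf\Big\rangle.$$
We have $|u_0|\leq CS^2$. Since $(u-w)^3$ has mean zero, $|\langle\int_0^uf\rangle|\leq C(S^2\|w\|_{L^2}+S^4)$. Therefore $\|w\|_{H^1_\tau}\leq C(\eps S+S^2)$. Since $(u-w)^2$ has no first harmonic, $|G_1|\leq C(\eps S^2+S^3)$, so that $|u_1|\leq C\eps^{-2}(\eps S^2+S^3)$. Altogether $S\leq C(S^2/\eps+S^3/\eps^2+\eps S)$, whence $S\geq c\eps$.
\end{Proof}

\subsection{A formal expansion at infinity}\label{dirichlet}

Let $A=\alpha e^{-\eps z+i\tau}$ and $B=\alpha e^{-\eps z-i\tau}$. We look for a formal solution of \eqref{P} in the form
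$$\Phi(A,B)=A+B+\sum_{j+k\geq2}c_{jk}A^jB^k.$$
Let $F_{jk}=[A^jB^k]f(\Phi)$, where the bracket extracts a coefficient. The equation becomes
\begin{equation}\label{rec}
D_{jk}\,c_{jk}=-F_{jk},\qquad D_{jk}=1-j^2-k^2+\sigma jk,\qquad \sigma=2\,\frac{1-\eps^2}{1+\eps^2}.
\end{equation}
Only the $c_{j'k'}$ with $j'\leq j$, $k'\leq k$ and $j'+k'<j+k$ enter $F_{jk}$. Thus \eqref{rec} defines the $c_{jk}$ as rational functions of $\sigma$. If $f$ is odd, the terms with $j+k$ even vanish and are discarded. We denote by $\Phi_n$ the part of $\Phi$ of degree at most $n$.

Let $k\geq1$, $j=k+m$ and $n=j+k$. The divisor $D_{jk}$ vanishes at
\begin{equation}\label{res}
\sigma_k=\frac{j^2+k^2-1}{jk},\qquad\mbox{that is, at}\qquad \eps_k=i\sqrt{\frac{m^2-1}{n^2-1}},
\end{equation}
and there $\nu_m=n\eps$. At this point,
$$(1+\eps_k^2)D_{j'k'}=1-(j'-k')^2+(m^2-1)\frac{(j'+k')^2-1}{n^2-1}.$$
For $2\leq j'+k'<n$, this is positive if $|j'-k'|\leq1$ and negative if $|j'-k'|\geq m$. Hence $\Phi_{n-1}$ has no pole at $\eps_k$, and we may define
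\begin{equation}\label{Rk}
\cR_k=F_{k+m,k}(\sigma_k).
\end{equation}
This is a polynomial in $a_2,\ldots,a_n$ with rational coefficients. For instance, $\cR_1=\frac5{12}a_2(2a_2^2-9a_3)+4a_4$ if $m=2$, and $\cR_1=5a_5-\frac32a_3^2$ if $m=3$.

\subsection{Estimates of the Chapman-Enskog expansion}

We now expand in powers of $\eps^2$ at fixed
$$y=y(z)=\frac{\cosh\eps z}{\eps},$$
the inverse of the soliton envelope. With $\cD=y\pa_y$, we have $\pa_z^2=-\pa_y^2+\eps^2\cD^2$, and
\begin{equation}\label{Py}
\cP(U)=\pa_\tau^2U+\pa_y^2U+U-\eps^2(\cD^2-1)U+(1+\eps^2)f(U).
\end{equation}
For $\eps=0$, this is the inner equation of \cite{sk,ggsz}. The coefficients of the expansion will be defined on the sectors
$$\Sigma^\pm=\{y:\ |y|\geq R,\ |\arg y\mp\pi/4|\leq3\pi/8\}.$$

\begin{proposition}\label{CE}
There are $R,c,C,\delta_0>0$ and functions $U_j^\pm(y,\tau)$, $j\geq0$, holomorphic in $y$ near $\Sigma^\pm$, with the following properties. Let $\eps$ be small and complex, let $N$ be an integer with $\delta_0/2\leq N|\eps|\leq\delta_0$, and set $U^\pm=\sum_{j<N}\eps^{2j}U_j^\pm$.
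\begin{enumerate}
\item[(i)] On $\Sigma^\pm$, we have $\|U^\pm\|_2+\|\cD U^\pm\|_2\leq C/|y|$ and
\begin{equation}\label{resid}
\|\cP(U^\pm)\|\leq Ce^{-c/|\eps|}|y|^{-2}.
\end{equation}
As $\eps\to0$, $U^\pm$ has the asymptotic expansion $\sum_j\eps^{2j}U_j^\pm$.
\item[(ii)] There is a real polynomial $U^\circ$ in $\eps^2$ and $1/y$, with coefficients depending on $\tau$, such that $U^\circ(-y,\tau+\pi)=U^\circ(y,\tau)$. For $|y|\geq1/(10|\eps|)$, it satisfies \eqref{resid} and, for $r=0,1,2$,
$$\Big\|\cD^r\Big(U^\circ-\frac{2b_\eps\cos\tau}{y}\Big)\Big\|_2\leq\frac{C}{|y|^2},\qquad
\|\cD^r(U^\circ-U^\pm)\|_2\leq\frac{Ce^{-c/|\eps|}}{|y|^2}\quad\mbox{if }y\in\Sigma^\pm.$$
Here $b_\eps=b_*+O(\eps^2)$, and $b_\eps$ changes by $O(e^{-c/|\eps|})$ when $N$ is changed.
\end{enumerate}
All these functions are even in $\tau$, and have only odd harmonics if $f$ is odd.
\end{proposition}
\begin{Proof} We use convolution algebras in the Borel plane, as in \cite{co}.

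\step{Step 1: rescaling.} Let $h>0$ be small, $Y=hy$ and $\teps=\eps/h$. We write $U=h(2b\cos\tau+hV)$, where $b=b(Y)$, and $V$ is even in $\tau$ and has no harmonics $\pm1$. Set
$$F=h^{-2}f(U)=a_2(2b\cos\tau)^2+h\big(4a_2bV\cos\tau+a_3(2b\cos\tau)^3\big)+O(h^2).$$
The first term has no first harmonic, so $h^{-1}F_1$ is regular at $h=0$. The equation $\cP(U)=0$ becomes
\begin{align}
&b''+h^{-1}F_1-\teps^2\big((\cD^2-1)b-hF_1\big)=0,\label{eqb}\\
&V_l+Q_h\big(F_l-h^2\teps^2(\cD^2V_l-V_l-F_l)\big)=0,\qquad l\neq\pm1,\label{eqV}
\end{align}
with $Q_h=(1-l^2+h^2\pa_Y^2)^{-1}$. For $h=\teps=0$, it reduces to $V_0=-2a_2b^2$, $V_{\pm2}=a_2b^2/3$ and $b''=\Lambda b^3$. This {\em limit system} has the solution $b=b_*/Y$.

\step{Step 2: function spaces.} We take the Borel transform $Y^{-n}\mapsto\xi^{n-1}/(n-1)!$. Products become convolutions, $\pa_Y^2$ becomes $\xi^2$, and $\cD$ becomes $-\pa_\xi\xi$. For $\rho\in[1/2,1]$ and $q\in\{2,4\}$, let $E^q_\rho$ be the space of holomorphic functions on
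$$\{|\xi|<\rho\}\cup\{|\arg\xi+\pi/4|<\rho\pi/8\}$$
for which $\sup(1+|\xi|)^qe^{-|\xi|/\rho}\|\hat U(\xi)\|_2$ is finite. On the disc, we impose the parity $\hat U(-\xi,\tau+\pi)=-\hat U(\xi,\tau)$, so that $\hat b$ is even. If $f$ is odd, we keep only odd harmonics. The following facts hold uniformly in $\rho$.

First, $E_\rho^q$ is an algebra for convolution along segments, and its norm increases with $\rho$. Second, Cauchy's estimate on discs of radius $c(\rho-\rho')|\xi|$ shows that $\cD:E^q_\rho\to E^q_{\rho'}$ has norm at most $C/(\rho-\rho')$. Third, $|1-l^2+h^2\xi^2|\geq c$ on the domain for $l\neq\pm1$. Hence $Q_h$ is bounded on $E^2_\rho$, and $Q_h-Q_0:E^4_\rho\to E^2_\rho$ has norm $O(h^2)$.

Fourth, consider the linearization $\hat b\mapsto\xi^2\hat b-6\,\xi*\hat b$ of $b''-\Lambda b^3$. It is an isomorphism from the even functions of $E^4_\rho$ onto the even functions of $E^2_\rho$ which vanish at $0$. Indeed, if the image is $G=G_2\xi^2+\tilde G$ with $\tilde G=O(\xi^4)$, then $\phi=\xi*\hat b$ solves $\xi^2\phi''-6\phi=G$. The only solution which is even near $0$ is
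$$\phi=-\frac{G_2}{4}\xi^2+\frac15\Big(\xi^3\int_0^\xi t^{-4}\tilde G(t)\,dt-\xi^{-2}\int_0^\xi t\,\tilde G(t)\,dt\Big).$$
It is bounded in $E^2_\rho$, and $\hat b=(G+6\phi)/\xi^2$.

\step{Step 3: Gevrey bounds.} Let $\delta>0$ be small and $N\geq1$. We consider polynomials in $\teps^2$ modulo $\teps^{2N}$, with the algebra norms
$$\sum_{j<N}(\delta/N)^{2j}\,\|\hat U_j\|_{E^q_{\rho_j}},\qquad\rho_j=1-\frac{j}{2N}.$$
For these norms, $\teps^2$ and $\teps^2\cD^2$ have norm $O(\delta^2)$, uniformly in $N$. We take $\hat b$ with $q=4$ and $\hat V$ with $q=2$. The Borel transform of the left side of \eqref{eqb} is even and vanishes at $\xi=0$, because convolutions and $(\cD^2-1)\hat b$ do.

By Step 2, the system \eqref{eqb}--\eqref{eqV} differs from the limit system by $O(h+\delta^2)$, in $C^1$ on bounded sets. The linearization of the limit system is invertible, as one sees by eliminating $V$. We fix $h$ and $\delta$ small. The contraction principle then gives a unique solution near that of the limit system, bounded uniformly in $N$.

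The coefficients $\hat U_j$ do not depend on $N$. Indeed, $\hat U_0$ is the solution for $N=1$, and each further coefficient solves a linear equation whose operator is invertible for $\rho=1/2$. Taking $N=j+1$, we get $\|\hat U_j\|_{E^2_{1/2}}\leq C((j+1)/\delta)^{2j}$. The same construction applies on the disc alone, so by uniqueness the Taylor coefficients at $\xi=0$ are real. The terms of order $Y^{-1}$ in \eqref{eqV} give $\hat V(0)=0$. The terms of order $Y^{-3}$ in \eqref{eqb} give $\hat b(0)=b_*$ at order zero in $\teps$.

\step{Step 4: truncation.} Let $U_j^+$ be the Laplace transform of $\hat U_j$ along $\arg\xi=-\pi/4$, expressed in the variables $y$ and $\eps$, and let $U_j^-(y)=\overline{U_j^+(\bar y)}$. For $R$ large, the integrals converge on a sector slightly larger than $\Sigma^+$. Derivatives are therefore controlled by Cauchy's estimates.

Take $\delta_0\leq h\delta/2$, so that $|\teps|\leq\delta/(2N)$. By \eqref{Py}, $\cP(U^+)$ is the sum of $-\eps^{2N}(\cD^2-1)U^+_{N-1}$ and of the terms of order $\geq N$ in $\eps^2$ of $(1+\eps^2)f(U^+)$. The Borel transforms of both are $O(4^{-N})$ in $E^2_{1/2}$ and vanish at $\xi=0$. This proves \eqref{resid}. The rest of (i) follows from the bounds on $\hat U_j$.

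Let $U^\circ$ consist of the first $N$ terms of the expansion of $U^+$ in powers of $1/y$. Taylor's formula under the Laplace integral gives $\|U^\pm-U^\circ\|_2\leq C(CN/|Y|)^N/|Y|$. For $|y|\geq1/(20|\eps|)$ and $\delta_0$ small, this is at most $Ce^{-c/|\eps|}|y|^{-2}$. The symmetry of $U^\circ$ comes from the parity condition. The four sectors $\Sigma^\pm$, $-\Sigma^\pm$ cover all directions, so $U^\circ$ inherits \eqref{resid}. The remaining assertions follow from Step 3.
\end{Proof}

\subsection{Exact solutions near approximate ones}\label{exact}

Fix $z_0\in\R$ and $\varphi\in\{0,\pi/8\}$. Set
$$s=\re\big((z-z_0)e^{i\varphi}\big),\qquad\kappa=\re(\eps e^{-i\varphi}),$$
and assume that $\kappa\geq|\eps|^{5/4}$. The domain $\Omega$ is the ray $z_0+e^{-i\varphi}\R_+$. When $\varphi=0$ and $\eps$ is real, $\Omega$ may also be a closed convex set which contains $z_0$, is stable under translations to the right, and lies in the cone $|\im z|\leq3s$. Functions on such a set are continuous, and holomorphic in the interior.

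Let $\cH=\{0\}$ if $\varphi=0$, and $\cH=\Z\setminus\{\pm1\}$ if $\varphi=\pi/8$. We denote by $\Pi$ the projection on the harmonics in $\cH$. Then
$$\re(\nu_le^{-i\varphi})\geq c_0>0\quad(l\in\cH),\qquad|\re(\nu_le^{-i\varphi})|\leq\kappa\quad(l\notin\cH).$$

\begin{proposition}\label{shadow}
There are constants $\Gamma,C,\eta_0$ with the following property. For $0<\eta\leq\eta_0$ and $0<\kappa'\leq\kappa$, set
$$q(s)=\eta e^{-\kappa's/2},\qquad W(s)=\exp\Big(-\tfrac32\kappa s-\Gamma\int_0^sq\Big).$$
Assume that $\|U\|\leq q^2$ and $\|\cP(U)\|\leq re^{-2\kappa s}$ on $\Omega$. Let $d\in\Pi\W$ be such that
$$\varrho:=\|d\|+r\kappa^{-2}e^{2\Gamma\eta/\kappa'}\leq\eta^2/C.$$
Then \eqref{P} has exactly one solution on $\Omega$ with
$$\|u\|\leq2q^2,\qquad u-U=O(e^{-3\kappa s/2}),\qquad\Pi\,\pa_z(u-U)(z_0)=d,$$
and this solution satisfies $\|u-U\|+\|\pa_z(u-U)\|\leq C\varrho\,W$.
\end{proposition}
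\begin{Proof}
The function $v=u-U$ must solve $v_l''-\nu_l^2v_l=G_l$, where
\begin{equation}\label{G}
G=(1+\eps^2)\big(f(U+v)-f(U)\big)+\cP(U).
\end{equation}
In view of the decay and of the condition at $z_0$, this is equivalent to \eqref{ivp} for $l\notin\cH$ and, for $l\in\cH$, to
\begin{equation}\label{bvp}
\begin{split}
v_l(z)=-\frac{d_l}{\nu_l}e^{\nu_l(z_0-z)}-\frac1{2\nu_l}\Big(&\int_z^\infty e^{\nu_l(z-z')}G_l\,dz'+\int_{z_0}^ze^{\nu_l(z'-z)}G_l\,dz'\\
&+\int_{z_0}^\infty e^{\nu_l(2z_0-z-z')}G_l\,dz'\Big).
\end{split}
\end{equation}
The paths are segments, or rays of direction $e^{-i\varphi}$. We use the norm $\sup\|v\|/W$.

For $l\notin\cH$, the kernel in \eqref{ivp} is at most $(s'-s)e^{\kappa(s'-s)}$. Since $q$ decreases, $(s'-s)q(s')\leq\int_s^{s'}q$, and
$$\int_s^\infty(s'-s)e^{\kappa(s'-s)}q(s')^2W(s')\,ds'\leq W(s)\int_0^\infty te^{-\Gamma t}dt=\Gamma^{-2}W(s).$$
For $l\in\cH$, the kernels are at most $Ce^{-c_0|s-s'|}$. If $\Gamma\eta+\frac32\kappa\leq c_0/2$, they send $q^2W$ to at most $C\eta^2W$.

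Now $f$ has Lipschitz constant $Cq^2$ on the ball of radius $2q^2$. Taking $\Gamma$ large and then $\eta_0$ small, we obtain a contraction on the set $\|U+v\|\leq2q^2$; this gives uniqueness. The terms $d$ and $\cP(U)$ contribute at most $C\varrho W$, since $\int_0^\infty q=2\eta/\kappa'$. As $W\leq e^{-\kappa's}$, the ball $\|v\|\leq\eta^2W$ lies in that set and is invariant, which gives existence. Differentiating \eqref{ivp} and \eqref{bvp} gives the bound on $\pa_zv$.
\end{Proof}

\begin{remark}\label{hol}
If $\eps$, $U$ and $d$ depend holomorphically on parameters and $\kappa'=\kappa/2$, then so does $u$. Indeed, $W$ can be kept fixed near a given value of the parameters, and $u$ is a uniform limit of holomorphic iterates. The iteration preserves evenness in $\tau$ and, for odd $f$, the absence of even harmonics.
\end{remark}

\section{From a sequence of breathers to a continuum}\label{s3}

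We first show that small breathers make the two sums $U^\pm$ coincide. We then use this identity for complex $\eps$.

\subsection{Matching of the two sums}

\begin{proposition}\label{match}
If \eqref{kg} has small breathers, then $U_j^+=U_j^-$ on $\Sigma^+\cap\Sigma^-$ for all $j$.
\end{proposition}
\begin{Proof}
We consider $(\eps,M)$-breathers $u$ along a sequence $\eps\to0$. A quantity is called negligible if it is $O(e^{-c'/\eps})$ for some $c'>0$. We use Proposition \ref{shadow} with $\varphi=0$, $\kappa'=\eps/M$, and a fixed $\eta$ such that $2\Gamma\eta M<c/2$, where $c$ is the constant of \eqref{resid}. Then $W(s)$ is negligible for $s\geq1/(2\eps)$.

\step{Step 1: the breather on the real line.} Write the number $\alpha$ of Lemma \ref{apriori} as $2\eps b_\eps e^{\eps x_+-i\tau_+}$, and let $U=U^\circ(y(z-x_+),\tau-\tau_+)$. If $\alpha=0$, we put $x_+=-\infty$ and $U=0$. In all cases $u-U=O(e^{-3\eps z/2})$.

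Fix $\ell>0$ and take $z_0=\max(x_+,0)-\ell/\eps$. On $[z_0,\infty)$, both $\|u\|$ and $\|U\|$ are at most $C_\ell\,\eps e^{-\eps s/M}\leq q^2$, and $d=u_0'(z_0)-U_0'(z_0)$ is $O(\eps)$. By the uniqueness statement of Proposition \ref{shadow}, $u-U$ is negligible for $z\geq z_0+1/\eps$.

If $x_+>0$, we evaluate at $z=x_+$ and use \eqref{loc} to get $\eps x_+\leq C$. If $x_+\leq0$, we take $\ell$ large and evaluate at a point where $|u|\geq c\eps$. Such a point satisfies $\eps|z|\leq C$, so $\eps x_+\geq-C$. These constants do not depend on $\ell$. Arguing from the left, we find likewise $x_-$ and $\tau_-$, with $\eps|x_-|\leq C$.

For $\ell$ large, both approximations hold on an interval containing the points within $1/\eps$ of $x_+$ or $x_-$. By Proposition \ref{CE}(ii), the first harmonic of $U^\circ(y(z))$ is positive and decreases with $|z|$. Its slope is of order $\eps^2$ when $\eps|z|$ is of order one. Comparing first harmonics at $z=\max(x_+,x_-)+1/\eps$, we see that $x_+-x_-$ and $\tau_+-\tau_-$ (modulo $2\pi$) are negligible. We translate so that $x_+=\tau_+=0$.

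\step{Step 2: continuation towards the singularity.} Let $L=\pi/(2\eps)$, $z_0=-L/3$ and
$$\Omega=\{z:\ 0\leq\im z\leq L-r_0,\ \ 3\re z\geq\im z-L\},$$
where $r_0$ is a large constant. For $z=x+i(L-t)\in\Omega$,
$$y=\eps^{-1}\big(\cosh\eps x\,\sin\eps t+i\sinh\eps x\,\cos\eps t\big).$$
Hence $\re y\geq\frac2\pi r_0\cosh\eps x$. For $x<0$, we have $|\im y|/\re y\leq\frac13\eps t\cot\eps t\leq\frac13$. Thus $y\in\Sigma^+$, and $\|U^+\|\leq Cr_0^{-1}e^{-\eps s}\leq q^2$ on $\Omega$.

We apply Proposition \ref{shadow} on $\Omega$ to $U^+(y(z))$, with the value of $d$ given by the breather. By uniqueness on $[z_0,\infty)$, the solution obtained extends $u$. So $u$ continues holomorphically to $\Omega$, and $u-U^+$ is negligible for $\re z\geq0$.

The same argument applies to $u(x_--z,\tau+\tau_-)$ on the complex conjugate of $\Omega$, with $U^-$ in place of $U^+$. It gives a second continuation of $u$ into the upper half-plane. The two continuations agree on a real interval, hence on the convex intersection of their domains. We evaluate at $z=i(L-t)$ with $2r_0\leq t\leq3r_0$, where $y=\eps^{-1}\sin\eps t$. Since $x_-$ and $\tau_-$ are negligible, $U^+(y)-U^-(y)$ is negligible for $y$ in a fixed real interval.

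The two asymptotic series of Proposition \ref{CE}(i) therefore have the same coefficients on this interval. We conclude by analytic continuation.
\end{Proof}

\subsection{Holomorphic families of solutions}

For $\eps_0$ small, we introduce the domains
$$\cI=\{|\eps|<\eps_0,\ \re\eps>|\eps|^{5/4}\},\qquad\cS=\{0<|\eps|<\eps_0,\ -\pi/16<\arg\eps<9\pi/16\}.$$

\begin{proposition}\label{family}
Let $z_0=0$, and consider one of the following situations:
\begin{enumerate}
\item[(a)] $\varphi=0$, $\eps\in\cI$, and $U_j^+=U_j^-$ on $\Sigma^+\cap\Sigma^-$ for all $j$;
\item[(b)] $\varphi=\pi/8$ and $\eps\in\cS$.
\end{enumerate}
Then \eqref{P} has a solution on the ray $e^{-i\varphi}\R_+$, holomorphic in $\eps$, such that
\begin{equation}\label{amp}
u=2\alpha(\eps)e^{-\eps z}\cos\tau+O(e^{-3\kappa s/2})
\end{equation}
locally uniformly in $\eps$, with $\alpha$ holomorphic and nowhere zero. Moreover, $u_l'(0)=0$ for $l\in\cH\cup\{\pm1\}$, and $\|\pa_zu(0)\|\leq Ce^{-c'/|\eps|}$ for some $c'>0$.
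\end{proposition}
\begin{Proof} We introduce a complex shift $\zeta$, $|\zeta|\leq1$, and put $X=\eps(z+\zeta)$ and $y=\eps^{-1}\cosh X$.

\step{Step 1: an approximate solution.} We have $|\cosh X|\geq\cos1$ for $|X|\leq1$, and always $|\cosh X|\geq\sinh|\re X|$. In both situations, this gives
$$1/|y|\leq C|\eps|^{3/4}e^{-\kappa s}.$$
In situation (b), it also gives $|\cosh X|\geq1/10$, and we take $U=U^\circ(y)$.

In situation (a), the ray may pass close to the zeros $X_n=i\pi(n+1/2)$ of $\cosh$. By hypothesis, $U^+$ and $U^-$ define a single function $U^*$ on $\{|y|\geq R,\ |\arg y|\leq5\pi/8\}$. In the component of $\{|\cosh X|\leq1/4\}$ which contains $X_n$,
$$y=i(-1)^n\Big(z+\zeta-\frac{X_n}{\eps}\Big)\frac{\sinh(X-X_n)}{X-X_n}.$$
The last factor has argument less than $\pi/8$ in modulus. The imaginary part of $z+\zeta-X_n/\eps$ is independent of $z$, and has modulus at least $|\eps|^{-3/4}$. Hence either $y$ stays in the domain of $U^*$ throughout this component, or $-y$ does.

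Accordingly, we take $U=U^*(y,\tau)$ or $U=U^*(-y,\tau+\pi)$ where $|\cosh\eps z|\leq1/8$. We take $U=U^\circ(y)$ where $|\cosh\eps z|\geq1/5$, and interpolate by a smooth cut-off function of $\eps z$. By Proposition \ref{CE}(ii), the functions being glued are exponentially close. In both situations, therefore,
$$\|U\|\leq C|\eps|^{3/4}e^{-\kappa s},\qquad\|\cP(U)\|\leq Ce^{-c/|\eps|}e^{-2\kappa s}.$$

\step{Step 2: centering.} Near $z=0$ we have $U=U^\circ$, so that
$$\pa_zU(0)=\eps\tanh(\eps\zeta)\,\cD U^\circ=-2b_*\eps^3\zeta\cos\tau+O(|\eps|^4|\zeta|).$$
We apply Proposition \ref{shadow} with $\eta=C|\eps|^{3/8}$, $\kappa'=\kappa/2$ and $d=-\Pi\,\pa_zU(0)$. Since $\eta/\kappa'\leq C|\eps|^{-7/8}$, we have $\varrho\leq C(|\eps|^4|\zeta|+e^{-c/(2|\eps|)})$. We obtain a solution, even in $\tau$ and holomorphic in $\zeta$, with $\Pi\,\pa_zu(0)=0$ and
$$\pa_zu(0)=-2b_*\eps^3\zeta\cos\tau+O\big(|\eps|^4|\zeta|+e^{-c/(2|\eps|)}\big).$$
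By Rouch\'e's theorem, $u_1'(0)$ has exactly one zero in $|\zeta|<1$. This zero is simple, and exponentially small in $1/|\eps|$. For this value of $\zeta$, all the stated estimates hold, with $\alpha=2\eps b_\eps e^{-\eps\zeta}$.

\step{Step 3: dependence on $\eps$.} For a given $\alpha$, Proposition \ref{shadow} shows that at most one solution satisfies \eqref{amp}, $\|u\|\leq2q^2$ and $\Pi\,\pa_zu(0)=0$. Changing $N$ amounts to an exponentially small shift of $\zeta$. Hence the solution of Step 2 depends neither on $N$ nor on the cut-off. Both can be frozen near a given $\eps$. Holomorphy then follows from Remark \ref{hol} and the implicit function theorem.
\end{Proof}

\subsection{The dichotomy}

\begin{theorem}\label{dich}
Let $f$ satisfy Assumption \ref{ass}. If \eqref{kg} has small breathers, then for some $M$ it has an $(\eps,M)$-breather for every small $\eps>0$. More precisely, the solution of Proposition \ref{family}(a) then satisfies $\pa_zu(0)=0$, and its even extension is such a breather.
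\end{theorem}
\begin{Proof}
By Proposition \ref{match}, situation (a) applies. The function $\Delta(\eps)=\pa_zu(0)$ is holomorphic in $\cI$, and $\|\Delta(\eps)\|\leq Ce^{-c'/|\eps|}$. For $C_1$ large, the substitution
$$1/\eps=w+C_1(1+w)^{3/4}$$
maps the closed half-plane $\re w\geq0$ into $\cI$. Indeed,
$$\re(1/\eps)\geq C_1\cos(3\pi/8)\,|1+w|^{3/4},\qquad|1/\eps|\leq(1+C_1)|1+w|.$$
We obtain a holomorphic function of $w$ which is $O(e^{-c'|w|/2})$ in a closed half-plane. Such a function vanishes identically \cite[\S5.8]{ti}. Hence $\Delta(\eps)=0$ for all small $\eps>0$. For these values, $u$ is real by uniqueness, and $\|u\|\leq C\eps e^{-\eps z}$.
\end{Proof}

\section{An algebraic obstruction}\label{s4}

We now use the solutions of Proposition \ref{family}(b), which are defined for real as well as imaginary $\eps$. In this section, $u$ is this solution, $\varphi=\pi/8$, and $\Phi_n$ is evaluated with $\alpha=\alpha(\eps)$.

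\subsection{Amplitude of the radiation}

Let $\gamma_m=\re(\nu_me^{-i\varphi})$. Since $\sqrt3\sin\varphi<\cos\varphi$, this is the smallest of the rates $\re(\nu_le^{-i\varphi})$ among the harmonics $l\neq\pm1$ present in $u$.

\begin{lemma}\label{rad}
Let $\Phi_n$ be regular at a point of $\cS$, and let $v=u-\Phi_n$. Uniformly near this point, $v=O(e^{-\gamma s})$ for every $\gamma<\min(\gamma_m,(n+1)\kappa)$. If $(n+1)\kappa>\gamma_m$, the limit
$$H(\eps)=\lim_{s\to\infty}e^{\nu_mz}v_m(z)$$
exists and does not depend on $n$. It defines a holomorphic function on $\cS$ minus a discrete set.
\end{lemma}
\begin{Proof}
We work far out on the ray, where $\Phi_n$ is small. There $v_l''-\nu_l^2v_l=G_l$, with $G$ given by \eqref{G} for $U=\Phi_n$, so that
$$\|G\|\leq Ce^{-\kappa s}\|v\|+Ce^{-(n+1)\kappa s}.$$
By \eqref{amp}, $v=O(e^{-3\kappa s/2})$. Suppose that $v=O(e^{-\gamma s})$ with $\gamma>\kappa$. Formulas \eqref{ivp} and \eqref{bvp} then give $v=O(e^{-\gamma's})$ for every $\gamma'<\min(\gamma+\kappa,\gamma_m,(n+1)\kappa)$. Finitely many iterations prove the first claim.

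If $(n+1)\kappa>\gamma_m$, then $G$ decays at a rate larger than $\gamma_m$. Hence $v_m$ is the sum of $He^{-\nu_mz}$ and of the integral \eqref{ivp}, and the limit exists locally uniformly in $\eps$. The terms added by increasing $n$ decay too fast to change it. Finally, a single $n$ serves on each compact subset of $\cS$, and $\Phi_n$ has finitely many poles.
\end{Proof}

\subsection{Vanishing of the resonant coefficients}

\begin{theorem}\label{alg}
Let $f$ satisfy Assumption \ref{ass}. If \eqref{kg} has small breathers, then the numbers $\cR_k$ defined by \eqref{Rk} vanish for all large $k$.
\end{theorem}
\begin{Proof}
\step{Step 1: $H$ vanishes identically.} Let $\eps>0$ be small and outside the discrete set of Lemma \ref{rad}. Let $\zeta$ be the shift which corresponds to the breather of Theorem \ref{dich}. We apply Proposition \ref{shadow} in the version with horizontal integration, on the sector
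$$\Omega=\{-\pi/8\leq\arg z\leq0\}.$$
We take $U=U^\circ(y(z+\zeta))$, with the same $\eta$, $\kappa'$ and $d$ as for the breather. By uniqueness, the solution obtained coincides with the breather on $\R_+$. Its derivative at the vertex is therefore zero.

Its restriction to the lower edge then has the properties which characterize the solution of Proposition \ref{family}(b). Thus $u$ extends to a bounded holomorphic function on $\Omega$, which decays on $\R_+$.

The function $e^{\nu_mz}v_m(z)$ is of exponential type in $\Omega$. It tends to $H(\eps)$ on the lower edge, and to $0$ on $\R_+$ because $\nu_m$ is imaginary. By the Phragm\'en-Lindel\"of principle, it is bounded. A bounded holomorphic function in a sector cannot have different limits along the two edges \cite[\S5.64]{ti}. Hence $H(\eps)=0$, and $H\equiv0$ by analytic continuation.

\step{Step 2: resonance.} Let $k$ be so large that the point $\eps_k$ of \eqref{res} lies in $\cS$. Put $j=k+m$ and $n=j+k$. At $\eps_k$ we have $\gamma_m=n\kappa$, and $\Phi_{n-1}$ is regular. By Lemma \ref{rad}, $v=u-\Phi_{n-1}$ is $O(e^{-(n-1/4)\kappa s})$, uniformly near $\eps_k$. Consequently,
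$$v_m''-\nu_m^2v_m=(1+\eps^2)F_{jk}\,\alpha^ne^{-n\eps z}+O(e^{-(n+1/2)\kappa s}).$$
For $\eps\neq\eps_k$ close to $\eps_k$, it follows that
$$v_m=\frac{(1+\eps^2)F_{jk}\,\alpha^n}{n^2\eps^2-\nu_m^2}\,e^{-n\eps z}+H(\eps)e^{-\nu_mz}+\tilde v,$$
where $\tilde v$ is the integral \eqref{ivp} of the remainder. The coefficient of $e^{-\nu_mz}$ is indeed $H$, because the first term is the harmonic $m$ of $\Phi_n-\Phi_{n-1}$.

At a fixed point far out on the ray, $v_m$ and $\tilde v$ stay bounded as $\eps\to\eps_k$. The denominator tends to zero, while $H=0$ and $\alpha(\eps_k)\neq0$. Therefore $F_{jk}(\sigma_k)=0$.
\end{Proof}

\section{Applications}\label{s5}

In this section, we prove the result announced in the Introduction.

\begin{theorem}\label{main}
Let $f(u)=a_2u^2+a_3u^3$ with real coefficients and $10a_2^2>9a_3$. Then \eqref{kg} has no small breathers: for every $M\geq1$ and all small enough $\eps>0$, the only real continuous solution of period $2\pi\sqrt{1+\eps^2}$ which satisfies \eqref{loc} is $u=0$.

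In particular, this holds for the $\phi^4$ equation $\pa_t^2\phi-\pa_x^2\phi+\frac12(\phi^3-\phi)=0$ with $\phi=1+u$, and for the cubic equation $\pa_t^2u-\pa_x^2u+u-u^3=0$.
\end{theorem}

By Theorem \ref{alg}, it suffices to find infinitely many $k$ with $\cR_k\neq0$. We do so in the next two subsections, after some common preparation.

On series in one variable, $\theta$ denotes the Euler operator $A\pa_A$ or $B\pa_B$. The series $K(A)=\Phi(A,0)=\sum K_nA^n$, also used in \cite{br} to sum tree amplitudes, satisfies
$$\theta^2K=K+f(K),\qquad(\theta K)^2=K^2+\tfrac23a_2K^3+\tfrac12a_3K^4.$$
Explicitly,
$$K=\frac{A}{(1-r_1A)(1-r_2A)},\qquad r_1+r_2=\frac{a_2}3,\qquad(r_1-r_2)^2=\frac{a_3}2.$$

Let $p\geq5$ be prime, and let $\Z_{(p)}$ be the ring of rationals with denominator prime to $p$. Set $e_r=[A^p]K^r$. If $g$ has coefficients in $\Z_{(p)}[a_2,a_3]$, then $[A^p]\theta g\equiv0$ modulo $p$. We apply this to $g=\theta K$ and to $g=\theta K/K$, and we expand $e_1=(r_1^p-r_2^p)/(r_1-r_2)$ by the binomial formula. This gives
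\begin{equation}\label{er}
e_1+a_2e_2+a_3e_3\equiv0,\qquad2a_2e_1+3a_3e_2\equiv0,\qquad e_1\equiv(a_3/2)^{(p-1)/2}\pmod p.
\end{equation}

\subsection{The generic case}

Assume that $a_2a_3(2a_2^2-9a_3)\neq0$, so that $m=2$. Let $\cO$ be the ring generated over $\Z_{(p)}$ by $a_2$, $a_3$ and the inverse of this number. Only finitely many primes are invertible in a finitely generated domain of characteristic zero. Hence $p$ is not invertible in $\cO$ when $p$ is large. Congruences are understood in $\cO$.

We choose $k=(p-3)/2$ and $j=k+2$, so that $n=j+k=p-1$. With $\sigma=-2+\delta$,
$$D_{j'k'}=1-(j'+k')^2+\delta j'k'.$$
The resonance $\sigma_k$ corresponds to $\delta_k=(n^2-1)/(jk)$, which is $p$ times a unit. For $2\leq j'+k'<n$, the number $1-(j'+k')^2$ is a unit. Modulo $p^2$, the value $F_{jk}(\sigma_k)$ is therefore given by the Taylor expansion of $F_{jk}$ to first order in $\delta$.

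Expanding \eqref{rec} in $\delta$, we find
$$\Phi=K(A+B)+\delta\,\frac{AB}{(A+B)^2}\,\psi(A+B)+O(\delta^2),$$
where $\psi=\sum_{r\geq2}\psi_rA^r$ solves
\begin{equation}\label{psi}
(1-\theta^2+f'(K))\psi=\theta K-\theta^2K.
\end{equation}
Thus
$$F_{jk}=-D_{jk}c_{jk}=(n^2-1-\delta jk)\Big(\binom njK_n+\delta\binom{n-2}{j-1}\psi_n+O(\delta^2)\Big).$$
In the first order Taylor polynomial, the terms in $K_n$ cancel at $\delta=\delta_k$. We obtain
\begin{equation}\label{cong1}
\cR_k\equiv\delta_k\binom{n-2}{j-1}(n^2-1)\psi_n\pmod{p^2}.
\end{equation}

Since $\theta K$ solves the homogeneous form of \eqref{psi},
$$\theta\big(\theta K\,\theta\psi-\psi\,\theta^2K\big)=\tfrac12\theta\big((\theta K)^2\big)-(\theta K)^2.$$
We take the coefficient of $A^p$. As $\psi_2,\ldots,\psi_{n-1}$ belong to $\cO$ and $p(n-1)=n^2-1$, we get
$$(n^2-1)\psi_n\equiv-\mu\pmod p,\qquad\mu:=[A^p](\theta K)^2=e_2+\tfrac23a_2e_3+\tfrac12a_3e_4.$$
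The relation $[A^p]\theta(K\theta K)\equiv0$ reads $-\mu\equiv e_2+a_2e_3+a_3e_4$. Eliminating $e_4$ and using \eqref{er}, we find
$$3\mu\equiv e_2+\tfrac13a_2e_3\equiv\frac{a_2(2a_2^2-9a_3)}{9a_3^2}\Big(\frac{a_3}2\Big)^{(p-1)/2}\pmod p.$$
So $\mu$ is a unit modulo $p$, and so is the binomial coefficient in \eqref{cong1}. Hence $\cR_k\neq0$ for every large prime $p=2k+3$.

\subsection{The $\phi^4$, cubic and quadratic equations}

The substitution $u\mapsto\beta u$, with $\beta\neq0$ complex, multiplies $\cR_k$ by a power of $\beta$. The remaining cases thus reduce to
$$(a_2,a_3)=(3,2),\qquad(0,8),\qquad(6,0),$$
for which $K$ equals $A/(1-A)$, $A/(1-A^2)$ and $A/(1-A)^2$, respectively. Congruences are now in $\Z_{(p)}$. We choose $j=p$ and $k=p-m$, with $p$ large.

Then $p\sigma_k$ is a unit. For $1\leq j'<p$ and $1\leq k'\leq k$, it follows that $D_{j'k'}^{-1}$ is divisible by $p$. By induction on \eqref{rec},
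\begin{equation}\label{born}
c_{j'k'}\equiv0\pmod p,\qquad1\leq j'<p,\quad1\leq k'\leq k.
\end{equation}

Let $\psi(B)=\sum_{k'<k}c_{pk'}B^{k'}$, and let $\Phi^<$ be the part of $\Phi$ of degree less than $p$ in $A$ and at most $k$ in $B$. With $k^*=(p^2-1)/k$, we have $D_{pk'}=-(k'-k)(k'-k^*)$. The equations \eqref{rec} with first index $p$ therefore read, modulo $B^{k+1}$,
\begin{equation}\label{top}
\big(-(\theta-k)(\theta-k^*)+f'(K(B))\big)\psi+S=\cR_kB^k,\qquad S=[A^p]f(\Phi^<).
\end{equation}
By \eqref{born} and \eqref{er},
\begin{equation}\label{S}
S\equiv a_2e_2+a_3e_3+3a_3e_2K(B)\equiv-e_1\big(1+2a_2K(B)\big)\pmod p.
\end{equation}

To eliminate $\psi$, we set $\lambda=k-k^*\equiv k+1/k$ and use a power series $P(B)$ solving the adjoint equation
\begin{equation}\label{adj}
\theta(\theta-\lambda)P=f'(K)P.
\end{equation}
We multiply \eqref{top} by $P$ and take the coefficient of $B^k$. Since $(k'-k)(k'-k^*)=r(r-\lambda)$ for $r=k-k'$, the terms in $\psi$ cancel exactly, and
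\begin{equation}\label{pair}
P(0)\,\cR_k=[B^k](PS).
\end{equation}
In all three cases the potential $f'(K)$ is reflectionless, and $P$ is a polynomial in a rational function $T$. Its coefficients lie in $\Z_{(p)}$.

\step{The $\phi^4$ equation.} Here $m=2$ and $e_1=1$. With $T=(1+B)/(1-B)$, we have $\theta T=\frac12(T^2-1)$ and $f'(K)=\frac32(T^2-1)$. Equation \eqref{adj} is solved by
$$P=3T^2-3\lambda T+\lambda^2-1.$$
The coefficients of $B^k$ in $T$, $T^2$ and $T^3$ are $2$, $4k$ and $4k^2+2$. By \eqref{S}, $S\equiv-(3T-2)$. As $k\equiv-2$ and $\lambda\equiv-5/2$,
$$-P(0)\cR_k\equiv9(4k^2+2)-4k(9\lambda+6)+2(3\lambda^2+6\lambda-3)\equiv\frac{63}{2}\pmod p.$$

\step{The cubic equation.} Here $m=3$, $k$ is even, and $S\equiv-1$. With $T=(1+B^2)/(1-B^2)$, we have $\theta T=T^2-1$ and $f'(K)=6(T^2-1)$. We take
$$P=3T^2-\tfrac32\lambda T+\tfrac14\lambda^2-1.$$
The coefficients of $B^k$ in $T$ and $T^2$ are $2$ and $2k$. As $k\equiv-3$ and $\lambda\equiv-10/3$,
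$$-P(0)\cR_k\equiv6k-3\lambda\equiv-8\pmod p.$$

\step{The quadratic equation.} Here $m=2$ and $K_n=n$, so $e_1=p$ and we need $S$ modulo $p^2$. For the indices in \eqref{born}, $F_{j'k'}\equiv12j'k'$ modulo $p$. Hence $c_{j'k'}\equiv-12/\sigma_k$ modulo $p^2$, independently of $j'$.

In $S=6[A^p](\Phi^<)^2$, the products of two such coefficients vanish modulo $p^2$. So do the terms $12\sum_{j'=1}^{p-1}(p-j')c_{j'k'}$, because $\sum_{j'=1}^{p-1}(p-j')$ is divisible by $p$. Thus
$$S\equiv6e_2=p^3-p\equiv-p\pmod{p^2}.$$
With $T=(1+B)/(1-B)$, we have $f'(K)=3(T^2-1)$, and we take
$$P=15T^3-15\lambda T^2+(6\lambda^2-9)T+4\lambda-\lambda^3.$$
Then $[B^k]P=15(4k^2+2)-60\lambda k+12\lambda^2-18\equiv27$ modulo $p$, and \eqref{pair} gives
$$-P(0)\cR_k\equiv27p\pmod{p^2}.$$

\medskip
In each case, $\cR_{p-m}\neq0$ for every large prime $p$. This completes the proof of Theorem \ref{main}.

\begin{remark}
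For these equations, no choice of the initial profile in the class \eqref{loc} makes the two-scale solution stationary, although the Chapman-Enskog expansion exists to all orders. In particular, this expansion cannot converge to a solution in that class. By \eqref{sg}, the other alternative of Theorem \ref{dich} does occur for $u+f(u)=\sin u$. We do not know whether, up to scaling, this is the only analytic example.
\end{remark}

\end{document}
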